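\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Cb{\underline{C}}
\def\Lb{\underline{L}}
\def\chib{\underline{\chi}}
\def\chih{\widehat{\chi}}
\def\tr{\mathrm{tr}}
\def\g{{\bf g}}
\def\D{{\bf D}}
\def\pr{\partial}
\def\nab{\nabla}
\def\de{\delta}
\def\om{\omega}
\def\la{\lambda}
\def\Ga{\Gamma}
\def\OO{{\mathcal O}}
\def\TT{{\mathcal T}}
\def\FF{{\mathcal F}}
\def\II{{\mathcal I}}
\def\RR{{\mathcal R}}
\def\EE{{\mathcal E}}
\def\DD{{\mathcal D}}
\def\BB{{\mathcal B}}
\def\KK{{\mathcal K}}
\def\LL{{\mathcal L}}

\begin{document}

\title[Instability of naked singularities in vacuum]{The instability of Type I naked singularities of the Einstein vacuum equations}
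\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that a naked singularity of the Einstein vacuum equations in $3+1$ dimensions is unstable if its past light cone obeys scale-invariant bounds, satisfies a bunching inequality and carries a diverging blueshift. No symmetry, exact self-similarity or smallness is assumed. More precisely, we construct arbitrarily small perturbations of the data outside the cone which lead to a closed trapped surface arbitrarily close to the singularity. They are small in a scale-critical norm of bounded variation type, and in subcritical Sobolev and H\"older norms up to an exponent given by the blueshift. If the generators of the cone twist slowly, a single perturbation yields trapped surfaces converging to the singularity. The theorem applies to the naked singularities of Rodnianski and Shlapentokh-Rothman \cite{RSR}. \newline
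The proof constructs an approximate solution backwards from the trapped surface, and corrects it by an energy estimate which is insensitive to the twist.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The characteristic Cauchy problem of general relativity}
We study the Einstein vacuum equations
$$\mathbf{Ric}(\g)=0$$
for a Lorentzian metric $\g$ in dimension $4$, with data on two intersecting null hypersurfaces.

The first is an incoming cone $\Cb=[-1,0)\times\mathbb S^2$ with coordinates $(u,\theta)$. We set $r=-u$ and denote the level sets of $r$ by $S_r$. The singularity is the ideal point $r=0$, called the \emph{tip}. Let $\Lb=\pr_u+b$, with $b$ tangent to $S_r$, be a null generator of $\Cb$, and let $L$ be the outgoing null normal of $S_r$ with $\g(L,\Lb)=-1$. We write $\gamma,\chib,\chi,\zeta$ for the metric, the two null second fundamental forms and the torsion of $S_r$ in this frame. The \emph{blueshift} $\kappa>0$ is defined by
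$$\kappa\Lb\ \text{ is geodesic},\qquad \kappa=1\ \text{ on }S_1 .$$
These quantities are given. They satisfy the null structure equations along the generators, as they do on the boundary of any vacuum spacetime.

The second hypersurface is the outgoing light cone $H$ of $S_1$, with affine parameter $v\in[0,v_0]$ and $\pr_v=L$ on $S_1$. Its free datum is the shear $\chih(v,\theta)$, viewed by parallel transport as a trace-free symmetric tensor on $S_1$. We call $\chih$ an \emph{exterior datum} if it agrees at $v=0$ with the given shear of $S_1$, and if the Raychaudhuri equation $\pr_v\tr\chi=-\frac12(\tr\chi)^2-|\chih|^2$ has a bounded solution on $H$. Changing the exterior datum does not affect the past of the tip.

\subsection{Weak cosmic censorship and low regularity}
Penrose's weak cosmic censorship conjecture \cite{Pen} predicts that generic gravitational collapse produces no singularity visible from infinity. For a spherically symmetric scalar field, Christodoulou showed that such \emph{naked} singularities exist \cite{Chr94}, but are unstable \cite{Chr99}. The blueshift along their past cone amplifies small exterior perturbations of bounded variation until trapped surfaces form.

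The wish to repeat this argument in vacuum and without symmetry motivates the low regularity theory of the Einstein equations, in particular the bounded $L^2$-curvature theorem of Klainerman-Rodnianski-Szeftel \cite{KRS} and its localisations by Czimek \cite{Cz} and Czimek-Graf \cite{CG}. These results control solutions in rough norms. The present paper is concerned with the other half of the argument, the instability.

Christodoulou's theorem was reproved by Liu-Li \cite{LiuLi}, and extended to non-symmetric perturbations by Li-Liu \cite{LiLiu} and An \cite{An}. These are the closest earlier results; see also \cite{Cic} for $2+1$ dimensions. In all of them the singular cone is rotationally symmetric and the blueshift is caused by matter. In vacuum, the trapped surface theorems \cite{Chr09}, \cite{KR}, \cite{KLR}, \cite{AL} assume a Minkowskian incoming cone, while \cite{LR} allows a general cone but stays at a fixed distance from its tip.

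Vacuum naked singularities were constructed by Rodnianski and Shlapentokh-Rothman, see \cite{RSR} for the exterior and \cite{SR} for the interior. Their blueshift is caused by the shear of the cone, whose generators twist around the sphere infinitely often. To our knowledge, no naked singularity of the vacuum equations in $3+1$ dimensions was previously known to be unstable.

\subsection{The instability theorem}
Let $\nab$ be the connection of the round sphere. For $r'\le r$, let $\varphi_{r,r'}:S_r\to S_{r'}$ be the flow along the generators, viewed as a map of the round sphere.

\begin{definition}[Type I cone]\label{def:cone}
Let $\la\ge0$ and $\eta>0$. We say that $\Cb$ is a \emph{Type I cone of class $C^N$ with exponents $(\la,\eta)$} if the following holds.
\begin{enumerate}
\item {\bf Scale-invariant bounds.} The quantities
$$r^{-2}\gamma,\quad r^2\gamma^{-1},\quad rb,\quad \zeta,\quad r^{-1}\chi,\quad r\Lb(\log\kappa)$$
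are bounded with respect to the round metric, together with up to $N$ derivatives $r\pr_u$ and $\nab$. Moreover, $\sup_{\Cb}\, r\,\tr\chib<0$.
\item {\bf Exponents.} There is a constant $C$ such that for all $r'\le r$,
\begin{align}\label{eq:exponents}
C^{-1}\Big(\frac r{r'}\Big)^{-\la}\le\frac{\kappa\circ\varphi_{r,r'}}{\kappa}\le C\Big(\frac r{r'}\Big)^{\la},\qquad |d\varphi_{r,r'}|\le C\Big(\frac r{r'}\Big)^{\eta}.
\end{align}
\end{enumerate}
\end{definition}

Part (1) implies part (2) for some exponents. For $0\le\beta<1$, we measure perturbations of the shear in the norm
$$\|f\|_\beta:=\|f\|_{H^{1/2+\beta}(H)}+\Big\|\,\|f\|_{C^{0,\beta}_v}+\|\pr_vf\|_{L^1_v}\Big\|_{L^2(\mathbb S^2)} .$$
It corresponds to $H^{3/2+\beta}$ for the metric, and $\beta=0$ is the scale-critical case. Our main result is the following.

\begin{theorem}[Instability of Type I singularities]\label{thm:main}
Let $(\la,\eta)$ satisfy the \emph{bunching inequality}
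\begin{align}\label{eq:bunching}
\la+2\eta<1 .
\end{align}
There are integers $N'\le N$, depending only on $1-\la-2\eta$, with the following property. Let $\Cb$ be a Type I cone of class $C^N$ with exponents $(\la,\eta)$, let $0\le\beta<1$, and assume that
\begin{align}\label{eq:blue}
\BB(r):=\big\|(r\kappa)^{-1-\beta}\big\|_{L^2(S_r,\gamma)}\to0\quad\text{ as }r\to0 .
\end{align}
Let $\chih$ be an exterior datum of class $C^{N'}$, and let $\varepsilon>0$. Then,
\begin{enumerate}
\item {\bf Formation of a trapped surface.} There is an exterior datum $\chih'$ of class $C^{N'}$ with
\begin{align}\label{eq:close}
\|\chih'-\chih\|_\beta<\varepsilon,\qquad \chih'=\chih\ \text{ for }v\ge\varepsilon,
\end{align}
whose development contains a closed trapped surface. For some $r<\varepsilon$, this surface is a section of the outgoing light cone of $S_r$, and its area is comparable to $r^2$.
\item {\bf Trapped surfaces down to the tip.} There is a universal $\eta_0>0$ such that if $\eta\le\eta_0(1-\la)$, then there is an exterior datum satisfying \eqref{eq:close}, of class $C^{N'}$ for $v>0$, with a development containing such trapped surfaces for a sequence $r_j\to0$. The metric of this development is $C^2$ outside $\Cb$ and continuous up to $\Cb$.
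\end{enumerate}
\end{theorem}

The tip of a naked singularity is visible because the outgoing light cones of all the $S_r$ reach null infinity. In the perturbed spacetime, the light cone which carries the trapped surface has negative expansion from there on, and cannot do so.

\begin{remark}
If $\kappa\gtrsim r^{-\alpha}$ with $0<\alpha<1$, then \eqref{eq:blue} holds for all $\beta<\min\{1,\frac{\alpha}{1-\alpha}\}$. For a self-similar solution, $\frac{\alpha}{1-\alpha}$ is the H\"older exponent which scaling assigns to its own shear at $v=0$. For $\alpha>\frac13$ we may take $\beta=\frac12$, and the perturbation is small at the level of the $L^2$-curvature theory \cite{KRS}, \cite{Cz}, \cite{CG}.
\end{remark}

\begin{remark}
Let $a^2$ be the area element of $S_r$ relative to that of $S_1$, along the generators. Suppose that $a\simeq r$. Then $\kappa\simeq|\kappa\Lb a|$, and the Raychaudhuri equation reads $\Lb\log|\kappa\Lb a|=|\widehat{\chib}|^2/|\tr\chib|$. By dominated convergence, \eqref{eq:blue} holds with $\beta=0$ as soon as
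$$\int_0^1r\,|\widehat{\chib}|^2\,dr=\infty\quad\text{ along almost every generator.}$$
This is the analogue of Christodoulou's blueshift condition in \cite{Chr99}.
\end{remark}

\begin{corollary}\label{cor:RSR}
Consider a naked singularity of \cite{RSR} with sufficiently small parameter. There is $\beta>0$ such that its exterior datum is the limit in $L^2(\mathbb S^2;C^{0,\beta}_v)$ of exterior data whose developments contain closed trapped surfaces converging to the singularity.
\end{corollary}

Theorem \ref{thm:main} does not settle weak cosmic censorship. It says nothing about cones which violate Definition \ref{def:cone}, \eqref{eq:bunching} or \eqref{eq:blue}. It gives density of the unstable data, not a codimension statement as in \cite{Chr99}, and it does not describe the perturbed spacetime at late times. We also do not prove that the range of $\beta$ is optimal, although the results \cite{Si}, \cite{Zh} for the scalar field suggest stability above the exponent $\frac\alpha{1-\alpha}$.

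\subsection{Overview of the proof of Theorem \ref{thm:main}}
We want to trap a sphere of radius $r_*\ll1$ by a short pulse in the sense of \cite{Chr09}, of thickness $\de r_*$, where $\de$ is a small constant. The difficulty is to control the pulse over the whole range $r_*\le r\le1$, uniformly as $r_*\to0$. The twist makes angular derivatives grow like a power of $1/r_*$, and this loss can be much larger than the gain from the blueshift. We proceed in three steps.
\begin{enumerate}
\item {\bf Approximate solutions.} In Section \ref{sec:approx}, we prescribe a smooth pulse at $r=r_*$ and iterate the transport equations \emph{backwards}. The pulse is then rough in the angles only at earlier times. There it is also much thinner, and \eqref{eq:bunching} says that it is not diffracted. Formal expansions of short pulses go back to \cite{RT}.
\item {\bf Stability.} In Section \ref{sec:stab}, we estimate the error forwards in time. We commute with angular derivatives weighted according to the parabolic scaling of \cite{KR}. The twist produces commutators of size one. We absorb them by reading one Bianchi equation as an elliptic equation on the spheres, whose source is damped by an exponential weight. As a result, the error grows at an arbitrarily small rate, whatever the twist.
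\item {\bf Size of the perturbation.} In Section \ref{sec:concl1}, we show that the sphere behind the pulse is trapped, and that the size of the pulse on $H$ is controlled by $\BB$.
\end{enumerate}
Part (2) follows by inserting a sequence of ever thinner pulses.

\subsection{Overview of the paper}
Section \ref{sec:def} fixes the notation and the gauge. Sections \ref{sec:approx}-\ref{sec:concl1} carry out the three steps above. Section \ref{sec:concl2} proves part (2) of Theorem \ref{thm:main} and Corollary \ref{cor:RSR}.

\section{Notations, definitions and prerequisites}\label{sec:def}

We use the following standard results.

\begin{theorem}[The characteristic Cauchy problem, \cite{Ren}, \cite{Luk}]\label{thm:local}
Consider vacuum characteristic data on compact portions of two null hypersurfaces which intersect in a sphere.
\begin{enumerate}
\item {\bf Existence.} If the data are smooth, they have a smooth development in a future neighbourhood of both hypersurfaces. Developments are unique on domains of dependence.
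\item {\bf Stability.} There is a universal integer $k$ such that the following holds. If the maximal development of data of class $C^k$ contains a compact set $\KK$, then so does that of all data which are sufficiently close in $C^k$. In suitable coordinates, the metrics on $\KK$ converge in $C^5$ as the data converge in $C^k$.
\end{enumerate}
\end{theorem}
Part (2) is the usual Cauchy stability, combined with the reduction to the spacelike Cauchy problem in \cite{Ren}. Our estimates involve boundedly many derivatives, on compact portions of $\Cb$ and $H$. After approximating the free data, we may thus assume in their proofs that all data are smooth.

\subsection{Weights}
We use two parameters $r_*,\de\in(0,1)$. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $r_*$ and $\de$. Set
$$s:=-\log r,\qquad \varrho:=\frac r{r_*},\qquad \nu:=\frac{1-\la-2\eta}2>0,\qquad \om:=\de^{1/2}\varrho^{-\nu}.$$
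We work in the range $0\le s\le s_*:=-\log r_*$. There $\om$ is increasing and $\int\om\,ds\lesssim\de^{1/2}$.

For a function $f$ on $\Cb$, we denote by $f'$ and $f_*$ its values at the points of the same generator on $S_{r'}$ and $S_{r_*}$. As above, $a^2$ is the area element of $S_r$ relative to $S_1$. Define
$$h^2:=\de\,\frac{r_*\kappa_*}{r\kappa}.$$
This will be the thickness of the pulse relative to $r$. By \eqref{eq:exponents},
\begin{align}\label{eq:h}
\de^{1/2}\varrho^{-1}\lesssim h\lesssim\om\varrho^{-\eta},\qquad \frac{a'}a\lesssim\Big(\frac{r'}r\Big)^{1-\eta}\quad\text{for }r'\le r.
\end{align}

By the square root of $r^{-2}\gamma$, we identify the tensors on $S_r$ with tensors on the round sphere. Below, they also depend on a variable $V\in[0,10]$.

\begin{definition}
Given a function $w(s,\theta)\geq0$, we write $f=\OO(w)$ if
$$|\pr_V^i\nab^jf|\lesssim w\varrho^{j\eta}$$
for all $i+j$ up to a large order.
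\end{definition}
This order drops by a bounded amount each time one of the lemmas below is applied. The number of applications depends only on $\nu$, and this determines $N$ and $N'$. By \eqref{eq:h}, the operator $h\nab$ maps $\OO(w)$ to $\OO(\om w)$.

We identify trace-free symmetric $2$-tensors with sections of a complex line bundle. Let $\TT$ be the projected covariant derivative along $r\Lb$ plus $\frac r2\tr\chib$, that is,
$$\TT=\pr_s+\nab_{rb}+\frac r2\tr\chib+i\vartheta,$$
where $\vartheta$ is real and bounded together with its derivatives. Then
\begin{align}\label{eq:skew}
\frac d{ds}\int_{S_r}|f|^2dA=2\,\mathrm{Re}\int_{S_r}\overline f\,\TT f\,dA .
\end{align}
For a weight $w$, let $\II w:=\int_s^{s_*}\frac{a'}a\,w'\,ds'$, the integral being taken along the generators.

\begin{lemma}\label{lem:transport}
We have $h^{\pm1}=\OO(h^{\pm1})$. If $\TT f=\OO(w)$ and $f=\OO(\de^{1/2})$ at $s=s_*$, then $f=\OO(\de^{1/2}a_*/a+\II w)$. If instead $f=0$ at $s=s_*$, then $f=\OO(\II w)$. Moreover,
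\begin{align}\label{eq:IL2}
\|\II w\|_{L^2(S_r)}\le\int_s^{s_*}\|w\|_{L^2(S_{r'})}\,ds'.
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:exponents}, induction on $j$ and variation of constants in the $j$-th variational equation, $|\nab^j\varphi_{r,r'}|\lesssim(r/r')^{j\eta}$. Here we use $\eta>0$. Hence, if a function with bounded derivatives is integrated along the generators from $s$ to $s'$, the $j$-th derivative of the result is $\lesssim(r/r')^{j\eta}$ for $j\ge1$. This applies to $\log(\kappa'/\kappa)$, to $\log(a'/a)$ and to the rotation generated by $\TT$. The solution operator of $\TT$ from $s'$ back to $s$ is the pull-back by $\varphi_{r,r'}$, times $a'/a$, times this rotation. The first three claims follow. The last one is Minkowski's inequality, since $\|a'w'/a\|_{L^2(S_r)}=\|w\|_{L^2(S_{r'})}$.
\end{proof}

\subsection{The gauge}
We use a rescaled version of the gauge of \cite{NP}, \cite{NU}. On $\Cb$, set
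$$e_4:=rh^2L,\qquad e_3:=r\Lb,\qquad e_A:=rh\,\widehat e_A\quad(A=1,2),$$
where $\widehat e_A$ is a local orthonormal frame of $S_r$. Extend $e_4=\pr_V$ geodesically, with $V=0$ on $\Cb$. Keep $s$ and $\theta$ constant along $e_4$, and transport $e_3,e_A$ parallelly. Then $\g(e_3,e_4)=-r^2h^2$ and $\g(e_A,e_B)=r^2h^2\de_{AB}$. The level sets of $s$ are the outgoing light cones of the $S_r$, and
$$e_3=\pr_s+rb+E_3^V\pr_V+hE_3^B\pr_B,\qquad e_A=hE_A^B\pr_B+E_A^V\pr_V .$$
On $H$ we have $v=h^2V$.

Define $\Ga$ by $\D_{e_{\sf a}}e_{\sf b}=\Ga_{\sf ab}{}^{\sf c}e_{\sf c}$, so that $\Ga_{4\sf b}{}^{\sf c}=0$. We give the indices $4,A,3$ the weights $1,0,-1$, counted negatively for an upper index. We write $\Ga_{(l)}$ for any component of weight $l\in\{1,0,-1,-2\}$. Let $Z:=(e_1+ie_2)/\sqrt2$, and let $\Psi_0,\dots,\Psi_4$ be $(rh)^{-2}$ times the Newman-Penrose components of the curvature in this frame. We subtract the round connection from $\Ga_{{\sf a}A}{}^B$ and let the frame act through $\nab$. All unknowns are then tensors on the round sphere.

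The structure equations and the Bianchi equations \cite{NP} read, for $0\le j\le3$,
\begin{align}
\pr_Ve_{\sf a}&=-\Ga_{{\sf a}4}{}^{\sf c}e_{\sf c},\label{eq:frame}\\
\pr_V\Ga_{(l)}&=\Psi_{1-l}+\sum_{l_1+l_2=l+1,\ l_1\ge0}\Ga_{(l_1)}\Ga_{(l_2)},\label{eq:conn}\\
\pr_V\Psi_{j+1}-\overline Z\Psi_j&=\sum_{l=-1}^1\Ga_{(l)}\Psi_{j+l},\label{eq:B4}\\
e_3\Psi_j-Z\Psi_{j+1}&=\sum_{l=-2}^1\Ga_{(l)}\Psi_{j+1+l}.\label{eq:B3}
\end{align}
The left-hand sides are exact, after a choice of signs for the $\Psi_j$. On the right of \eqref{eq:conn}-\eqref{eq:B3} we omit constant coefficients and complex conjugations, and $\Psi_i=0$ for $i\notin\{0,\dots,4\}$. The terms which can occur are dictated by the weights, $\Psi_j$ having weight $2-j$. We use two of the equations exactly.

First, the matrix $\mathsf X:=(\Ga_{A4}{}^B)$ is the second fundamental form associated to $e_4$. Identifying $\Psi_0$ with a trace-free symmetric matrix, we have
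\begin{align}\label{eq:riccati}
\pr_V\mathsf X=-\Psi_0-\mathsf X^2 .
\end{align}
Second, $\g(e_4,\kappa\Lb)=-\de r_*\kappa_*$ is constant along the generators of $\Cb$, so that $\Ga_{34}{}^4=0$ there. Therefore, at $V=0$, the terms of \eqref{eq:B3} with $j=0$ which contain $\Psi_0$ add up to $\TT\Psi_0$.

Let $X:=(E,\Ga,\Psi_1,\dots,\Psi_4)$ collect all unknowns except $\Psi_0$. Its value $\mathring X$ at $V=0$ is determined by the data on $\Cb$. By Definition \ref{def:cone}, the Gauss, Codazzi and Ricci equations, the evolution equation of $\chib$ and Lemma \ref{lem:transport},
\begin{align}\label{eq:cone}
\begin{aligned}
&\mathring\Ga_{(1)}=\OO(h^2),\quad\mathring\Ga_{(0)}=\OO(\om),\quad\mathring\Ga_{(-1)}=\OO(1),\quad\mathring\Ga_{(-2)}=0,\quad \mathring\Ga_{34}{}^4=0,\\
&\mathring\Psi_j=\OO(h^{4-j}),\quad\mathring E_A^B=\OO(1),\quad\mathring E_A^V=\mathring E_3^V=\mathring E_3^B=0 .
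\end{aligned}
\end{align}
The bound for $\mathring\Ga_{(0)}$ accounts for the terms $e_A(\log h)$.

\section{Construction of approximate solutions}\label{sec:approx}

\subsection{The equations on an outgoing light cone}
Fix $s$, and prescribe $\Psi_0=\psi(V,\theta)$. The equations \eqref{eq:frame}-\eqref{eq:B4} then form a triangular system of ordinary differential equations in $V$. One first solves for $\Ga_{(1)}$ and $E_A^B$, using \eqref{eq:riccati}. One then solves successively linear systems for the groups
$$(\Ga_{(0)},\Psi_1,E_A^V,E_3^B),\qquad(\Ga_{(-1)},\Psi_2,E_3^V),\qquad(\Ga_{(-2)},\Psi_3),\qquad\Psi_4,$$
whose coefficients and sources involve the earlier groups and their derivatives. We denote the solution with initial value $\mathring X$ by $X[\psi]$. Every vacuum solution satisfies $X=X[\Psi_0]$.

The equation \eqref{eq:B3} with $j=0$ now becomes $\TT\Psi_0=\FF[\Psi_0]$, where
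\begin{align}\label{eq:F}
\FF[\psi]:=Z\Psi_1+\Ga_{(0)}\Psi_1+\Ga_{(1)}\Psi_2+(\Ga_{(-1)}-\mathring\Ga_{(-1)})\psi-(E_3^V\pr_V+hE_3^B\nab_B)\psi
\end{align}
is evaluated on $X[\psi]$.

\begin{lemma}\label{lem:slice}
Let $\psi,\widetilde\psi=\OO(\om)$, with $\om$ sufficiently small. Then,
\begin{enumerate}
\item $X[\psi]$ exists for $0\le V\le10$, and $X[\psi]-\mathring X=\OO(\om)$.
\item If $\psi-\widetilde\psi=\OO(w)$, then
$$X[\psi]-X[\widetilde\psi]=\OO(w),\qquad\FF[\psi]-\FF[\widetilde\psi]=\OO(\om w).$$
If $\psi-\widetilde\psi=O(V^i)$ as $V\to0$, then both differences are $O(V^{i+1})$. The same holds for the linearisations of $X$ and $\FF$ at $\psi$.
\item $\FF[0]=\OO(h^4)$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\bf Proof of (1).} By \eqref{eq:cone}, if we insert $X=\mathring X$ and $\Psi_0=\psi$ in \eqref{eq:frame}-\eqref{eq:B4}, all the resulting expressions for $\pr_VX$ are $\OO(\om)$. The only nonlinear equation of the triangular system is \eqref{eq:riccati}, and its initial value and source are small. The claim follows from Gr\"onwall's inequality, applied to one group after the other and to the differentiated equations.

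{\bf Proof of (2).} The difference $X[\psi]-X[\widetilde\psi]$ solves a linear triangular system with coefficients $\OO(1)$, source $\OO(w)$ and initial value zero. This gives the first bound. By (1), the operator $Z$ maps $\OO(w)$ to $\OO(\om w)$. In \eqref{eq:F}, it acts on $\Psi_1=\OO(\om)$, and each of the other terms is a product of two factors $\OO(\om)$. This gives the second bound.

For the order of vanishing, note that $E_A^V$, $E_3^B$ and $\Ga_{(-1)}-\mathring\Ga_{(-1)}$ are $O(V)$, and that $E_3^V=O(V^2)$ because $\mathring\Ga_{34}{}^4=0$. So $Z$ preserves the order of vanishing, integration in $V$ raises it by one, and so do the last two terms of \eqref{eq:F}. The linearisations are treated in the same way.

{\bf Proof of (3).} For $\psi=0$, the expression \eqref{eq:F} is a frame component of the divergence of a Weyl tensor with $\Psi_0=0$. It therefore transforms homogeneously when the frame is rescaled by functions independent of $V$. Comparing with the frame in which $h$ is replaced by $1$, we get $\FF[0]=h^4f(s,h^2V,\theta)$. Here $f$ is computed from the same triangular system with $h=1$. By Definition \ref{def:cone}, it is bounded together with its derivatives for small values of its second argument.
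\end{proof}

For a function $\psi(s,V,\theta)$, we call $\RR:=\TT\psi-\FF[\psi]$ its \emph{defect}. The next lemma shows that the defect also controls the three remaining equations in \eqref{eq:B3}.

\begin{lemma}\label{lem:defect}
Let $\psi=\OO(\om)$, with $\om$ sufficiently small and $\RR=\OO(w)$. Then $(\psi,X[\psi])$ satisfies the equations \eqref{eq:B3} up to errors $\RR_j=\OO(w)$, $0\le j\le3$, which vanish at $V=0$ at least to the same order as $\RR$.
\end{lemma}
\begin{proof}
Fix $s_0$. Through \eqref{eq:riccati}, the function $\psi(s_0)$ defines characteristic data on $\{s=s_0\}$. By Theorem \ref{thm:local}, these data and the data on $\Cb$ have a development $(\Psi_0,X[\Psi_0])$ for $s$ slightly larger than $s_0$. At $s=s_0$ we have $\Psi_0=\psi$ and $\pr_s(\psi-\Psi_0)=\RR$. Hence $\pr_s(X[\psi]-X[\Psi_0])=dX[\psi]\RR$ at $s=s_0$. The derivative $\pr_s$ enters \eqref{eq:B3} only through the term $\pr_s\Psi_j$. So $\RR_0=\RR$, and $\RR_j$ is the $\Psi_j$-component of $dX[\psi]\RR$ for $j\ge1$. Now apply Lemma \ref{lem:slice}.
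\end{proof}

\subsection{The backward iteration}
Let $x^1,x^2,x^3$ be the Cartesian coordinates on $\mathbb S^2$. Let $f_1,f_2,f_3$ be smooth non-zero functions with disjoint supports in $(1,2)$, and let $F$ be the trace-free part of $\sum f_i(V)\,dx^i\otimes dx^i$ with respect to $r_*^{-2}\gamma$ on $S_{r_*}$. The derivatives of $F$ are bounded uniformly in $r_*$. After multiplying the $f_i$ by a constant, we have
\begin{align}\label{eq:profile}
\int_1^2|\pr_VF|^2dV\ge1\quad\text{ at every point of }S_{r_*}.
\end{align}
Fix $M\geq1$ with $M^2\ge4\sup_{\Cb}|r\,\tr\chi|$, and define the weight
$$p:=\de^{1/2}\frac{a_*}a+\II(h^4).$$
Since $1-\eta>\nu$, it follows from \eqref{eq:h} that $p\lesssim\om$.

\begin{proposition}\label{prop:approx}
Let $m\ge10$ be an integer and $\de$ sufficiently small. For every $r_*$, there is $\psi=\OO(p)$ on $0\le s\le s_*$ such that
$$\psi=-M\de^{1/2}\pr_V^2F\quad\text{ at }s=s_*,$$
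and whose defect is $O(V^{m+1})$ and satisfies
$$\RR=\OO(w),\qquad\|w\|_{L^2(S_r)}\le\de^{3/2}r_*\varrho^{-\nu}.$$
\end{proposition}
\begin{proof}
Solve
$$\TT\psi_0=0,\qquad\TT\psi_{i+1}=\FF[\psi_i],$$
always with the value $-M\de^{1/2}\pr_V^2F$ at $s=s_*$. The function $ap$ is non-increasing in $s$ along the generators, so that $\II(\om p)\lesssim\de^{1/2}p$. If $\psi_i=\OO(p)$, then $\FF[\psi_i]=\OO(\om p+h^4)$ by Lemma \ref{lem:slice}, and $\psi_{i+1}=\OO(p)$ by Lemma \ref{lem:transport}. Thus all iterates are $\OO(p)$. By the same two lemmas,
$$\psi_{i+1}-\psi_i=\OO(w_i),\qquad w_0:=p,\quad w_i:=\II(\om w_{i-1}),$$
and $\psi_{i+1}-\psi_i=O(V^i)$. We have $\|w_0\|_{L^2(S_r)}\lesssim\de^{1/2}r_*\varrho$. By \eqref{eq:IL2} and induction,
$$\|w_i\|_{L^2(S_r)}\lesssim\de^{(i+1)/2}\,r_*\,\varrho^{\max\{1-i\nu/2,\,0\}}.$$
Fix $n\ge m+1+2/\nu$ and set $\psi:=\psi_n$. Its defect is $\FF[\psi_{n-1}]-\FF[\psi_n]$. This is $O(V^n)$ and $\OO(\om w_{n-1})$, and $\|\om w_{n-1}\|_{L^2(S_r)}\lesssim\de^{(n+1)/2}r_*\varrho^{-\nu}$.
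\end{proof}

\section{The stability estimate}\label{sec:stab}

We write $D^I=\pr_V^i\,h^j\nab^j$ for $I=(i,j)$, and $|I|=i+j$. The integer $m\ge10$ is universal and is fixed in Section \ref{sec:concl2}.

\begin{proposition}\label{prop:stab}
Let $0<s_1\le s_*$. Let $\psi=\OO(\om)$ on $0\le s\le s_1$, and assume that its defect is $O(V^{m+1})$ and satisfies
$$\RR=\OO(w),\qquad\|w\|_{L^2(S_r)}\le\Lambda r_*\varrho^{-\nu}.$$
If $\om(s_1)$ and $\Lambda/\de$ are sufficiently small in terms of the implicit constants, then the development of the data with $\Psi_0=\psi$ on $H$ contains the slab
$$\{0\le s\le s_1,\ 0\le V\le9-\om^{1/2}\}.$$
In this slab, the level sets of $V+\om^{1/2}$ are spacelike, and
\begin{align}\label{eq:error}
\sum_{|I|\le m-3}\Big(|D^I(\Psi_0-\psi)|+|D^I(X-X[\psi])|\Big)\lesssim\frac\Lambda\de\,\om .
\end{align}
\end{proposition}

\begin{proof}
{\bf The equations for the error.} Let $\phi_j$ be the difference between $\Psi_j$ and its approximate value, and let $G$ collect the differences of $E$ and $\Ga$. By Lemma \ref{lem:defect},
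\begin{align}\label{eq:diff}
e_3\phi_j-Z\phi_{j+1}=\LL_j-\RR_j,\qquad\pr_V\phi_{j+1}-\overline Z\phi_j=\LL_j',\qquad\pr_VG=\LL'',
\end{align}
where $e_3$ and $Z$ belong to the exact solution. Each $\LL$ is a sum of terms which are linear or quadratic in $(\phi,G)$, and $\LL''$ does not contain $\phi_4$.

By \eqref{eq:cone} and Lemma \ref{lem:slice}, the components of $(\psi,X[\psi])$ are $O(\om)$, except for $E_A^B$, $\Ga_{(-1)}$ and $\Psi_4$, which are bounded. All their derivatives $D^I$ with $I\ne0$ are $O(\om)$. So all coefficients in \eqref{eq:diff} are bounded together with their derivatives $D^I$. Inspecting \eqref{eq:B4} and \eqref{eq:B3} for $j=0$, we find more:
\begin{itemize}
\item In $\LL_0'$, all linear terms have coefficients $O(\om)$.
\item The same holds in $\LL_0$, except for the term $\mathring\Ga_{(-1)}\phi_0$, which combines with $\pr_s+\nab_{rb}$ to give $\TT\phi_0$.
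\end{itemize}

The errors are $O(V^{m+1})$. Indeed, $\phi_0$ vanishes on $H$ and solves $\TT\phi_0=\FF[\Psi_0]-\FF[\psi]-\RR$. The claim follows from part (2) of Lemma \ref{lem:slice}, by induction on the order of vanishing. Consequently, no boundary terms arise at $V=0$ below.

{\bf The bootstrap assumption.} For a large constant $K$, define
$$\|f\|^2:=\sum_{|I|\le m}\int_0^{9-\om^{1/2}}\!\!\int_{S_r}e^{-KV}|D^If|^2\,dA\,dV,$$
$$\EE:=\sum_{j=0}^3\|\phi_j\|^2,\qquad\DD:=\sum_{j=1}^4\|\phi_j\|^2.$$
We write $C$ for constants which depend only on the cone and on $m$. We write $C_K$ for constants which may also depend on $K$ and on the implicit constants in the hypotheses. Assume that
\begin{align}\label{eq:boot}
\EE^{1/2}+\|G\|\le\de^{1/2}r_*\,\om .
\end{align}
Since $h\nab\log h=O(\om)$, the function $h$ is comparable to a constant on discs of radius $h$ in the round sphere. By \eqref{eq:h}, $rh\gtrsim\de^{1/2}r_*$. The Sobolev inequality on these discs therefore gives
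\begin{align}\label{eq:sob}
\sum_{|I|\le m-2}|D^If|\le C_K\,\de^{-1/2}r_*^{-1}\|f\| .
\end{align}
Every quadratic term in \eqref{eq:diff} contains a factor $G$, and in every term obtained by applying $D^I$, one of the two factors carries at most $m-2$ derivatives. By \eqref{eq:boot} and \eqref{eq:sob}, the quadratic terms thus obey the same bounds as linear terms with coefficients of size $C_K\om$.

It also follows that $E_3^V$ and $E_A^V$ are $O(\om)$. Since $\pr_s\om^{1/2}=\frac\nu2\om^{1/2}$, the function $f=V+\om^{1/2}$ satisfies $2\,e_3f\,e_4f>\sum(e_Af)^2$. So its level sets are spacelike.

{\bf The estimate for $G$.} Since $D^IG=0$ at $V=0$, we have $\|G\|\le\frac2K\|\pr_VG\|$. By \eqref{eq:diff}, for $K$ large and then $\om$ small,
\begin{align}\label{eq:G}
\|G\|\le\EE^{1/2}.
\end{align}

{\bf The elliptic estimate for $\phi_0$.} Let $\|\phi_0\|_{\rm ang}$ be the part of $\|\phi_0\|$ which contains at least one angular derivative. Up to terms $O(\om)D$, the operator $\overline Z$ is $h$ times the Cauchy-Riemann operator of the metric $r^{-2}\gamma$, which is uniformly elliptic. We apply the $L^2$-estimate for this operator on each sphere to $hD^I\phi_0$, $|I|\le m-1$. Derivatives falling on $h$ or on the coefficients, and the zeroth order term of that estimate, all gain a factor $\om$. Using $\overline Z\phi_0=\pr_V\phi_1-\LL_0'$ and \eqref{eq:G}, we get
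\begin{align}\label{eq:ell}
\|\phi_0\|_{\rm ang}\le C\|\phi_1\|+C_K\om\,\EE^{1/2}.
\end{align}

{\bf The energy estimate.} We apply $D^I$ to the first two equations in \eqref{eq:diff}. We multiply them by $e^{-KV}\overline{D^I\phi_j}$ and $e^{-KV}\overline{D^I\phi_{j+1}}$, respectively, add the real parts and integrate. The terms containing $Z$ combine to $-\mathrm{Re}\,Z(\overline{D^I\phi_j}\,D^I\phi_{j+1})$, which we integrate by parts. The terms containing $\pr_V\phi_{j+1}$ produce $K\DD$. The flux through the outer boundary is a positive multiple of
$$\Big(\frac\nu2\om^{1/2}+O(\om)\Big)|D^I\phi_j|^2+|D^I\phi_{j+1}|^2+O(\om)|D^I\phi_j||D^I\phi_{j+1}|\ \ge0 .$$

The commutators of $D^I$ with $Z$ and with $e_3-\pr_s-\nab_{rb}$, and the divergences of these vector fields with respect to the weighted measure, contribute at most $C_K\om(\EE+\DD)$. The commutator of $D^I$ with $\TT$, or with $\pr_s+\nab_{rb}$, vanishes if $I=(i,0)$. For $I=(i,j)$ with $j\geq1$, it consists of bounded multiples of $\pr_V^ih^j\nab^j$, coming from $\nab(rb)$ and $r\Lb(\log h)$, and of lower order terms with a factor $h$.

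Consider now the equation for $e_3\phi_0$. By \eqref{eq:skew} and the structure of $\LL_0$, its only contribution without a factor $\om$, apart from the defect, is at most $C\|\phi_0\|_{\rm ang}^2$. This is the effect of the twist, and \eqref{eq:ell} bounds it by $C\DD+C_K\om\EE$. Each of the other seven equations is multiplied by one of $\phi_1,\dots,\phi_4$. By \eqref{eq:G}, their terms without a factor $\om$ contribute at most $C\DD^{1/2}(\EE+\DD)^{1/2}$. Altogether,
$$\frac{d\EE}{ds}+K\DD\le C\DD+C\DD^{1/2}\EE^{1/2}+C_K\om(\EE+\DD)+C_K\EE^{1/2}\|w\|_{L^2(S_r)}.$$
We fix $K$ large in terms of $C$ and $\nu$, and then take $\om(s_1)$ small. This gives
$$\frac{d\EE}{ds}\le\nu\EE+C_K\EE^{1/2}\Lambda r_*\varrho^{-\nu}.$$
Now $\EE(0)=0$, and $\varrho^{-\nu}=e^{\nu(s-s_*)}$ grows faster than $e^{\nu s/2}$. Therefore
$$\EE^{1/2}\le C_K\Lambda r_*\varrho^{-\nu}=C_K\frac\Lambda\de\,\de^{1/2}r_*\om .$$
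Together with \eqref{eq:G}, this improves \eqref{eq:boot} if $\Lambda/\de$ is small. By \eqref{eq:sob} it implies \eqref{eq:error}, where $\phi_4$ is estimated by integrating its equation in $V$.

{\bf Continuation.} By Theorem \ref{thm:local}, the solution exists in our gauge for small $s$. As long as \eqref{eq:boot} holds, $E_A^B$ stays invertible, so the gauge is regular. For fixed parameters, the same energy identity at any higher order, with a larger $K$, is linear in the top order norm. Its boundary terms at $V=0$ are finite, since all transversal derivatives on $\Cb$ are determined by transport equations. So the solution extends smoothly to the last light cone. As the outer boundary is spacelike, Theorem \ref{thm:local} continues it further. This finishes the proof of Proposition \ref{prop:stab}.
\end{proof}

\section{The conclusion of the proof of part (1) of Theorem \ref{thm:main}}\label{sec:concl1}

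Let $\psi$ be given by Proposition \ref{prop:approx}. For $\de$ sufficiently small, independently of $r_*$, Proposition \ref{prop:stab} applies with $s_1=s_*$ and $\Lambda=\de^{3/2}$.

\begin{lemma}\label{lem:trapped}
For $\de$ sufficiently small, independently of $r_*$, the sphere $S=\{s=s_*,V=3\}$ is trapped. Its area is comparable to $r_*^2$.
\end{lemma}
\begin{proof}
At $s=s_*$ we have $h=\om=\de^{1/2}$. By \eqref{eq:error}, $\Psi_0=-M\de^{1/2}\pr_V^2F+O(\de)$. At $V=0$ we have $\mathsf X=O(\de)$ and $\tr\,\mathsf X=\de r_*\tr\chi\le\frac14M^2\de$. By \eqref{eq:riccati}, the trace-free part of $\mathsf X$ is $M\de^{1/2}\pr_VF+O(\de)$. Taking the trace of \eqref{eq:riccati} and using \eqref{eq:profile}, we obtain on $S$
$$\tr\,\mathsf X\le\tfrac14M^2\de-M^2\de+O(\de^{3/2})<0 .$$
So the outgoing expansion is negative.

With $z_A:=-E_A^V$, the sphere $S$ has tangent vectors $e_A+z_Ae_4$ and incoming null normal $e_3+z_Ae_A+\frac12|z|^2e_4$. Its incoming expansion is
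$$\Ga_{A3}{}^A+O(|z|+|Dz|)=r_*\tr\chib+O(\de^{1/2}),$$
which is negative by Definition \ref{def:cone}. The claim on the area follows from $E_A^B=\mathring E_A^B+O(\de^{1/2})$.
\end{proof}

From now on $\de$ is fixed, constants may depend on it, and we let $r_*\to0$.

Let $\chih^\sharp$ be the shear on $H\cap\{V\le10\}$, with respect to $\pr_v$, which corresponds to $\Psi_0=\psi$. Let $\xi(V)$ be a smooth cut-off with $\xi=1$ for $V\le4$ and $\xi=0$ for $V\ge5$. Define
\begin{align}\label{eq:datum}
\chih':=\chih+\xi(V)\,(\chih^\sharp-\chih).
\end{align}
The hypersurface $\{V+\om^{1/2}=4\}$ is spacelike. By uniqueness, the development of $\chih'$ contains the part of the slab to its past, and hence the trapped sphere $S$. The next lemma thus finishes the proof of part (1).

\begin{lemma}\label{lem:size}
The difference $f:=\chih'-\chih$ is supported in $\{v\le5h^2\}$, and on $H$,
\begin{align}\label{eq:f}
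f=h^{-2}\OO(q),\qquad q:=p+h^4,\qquad q/h\lesssim r_*^{\nu}.
\end{align}
As $r_*\to0$, we have $\|f\|_\beta\to0$, and $\chih'$ is an exterior datum.
\end{lemma}
\begin{proof}
By \eqref{eq:riccati} and \eqref{eq:cone}, $\mathsf X-\mathring{\mathsf X}=\OO(p+h^4)$ on $H$. Moreover, $h^2(\chih(v)-\chih(0))=\OO(h^4)$, because $\chih$ is regular up to $v=0$. This proves the first claim in \eqref{eq:f}.

On $H$ we have $a=1$, and $h^2=r'\kappa'h'^2$ for every $r'\in[r_*,1]$. By \eqref{eq:exponents} and \eqref{eq:h}, $a'(r'\kappa')^{-1/2}\lesssim r'^{\,\nu}$. Therefore
$$\frac ph\lesssim a_*(r_*\kappa_*)^{-1/2}+\int_0^{s_*}a'(r'\kappa')^{-1/2}h'^3\,ds'\lesssim r_*^\nu .$$
Also $h\lesssim r_*^\nu$ on $H$, and \eqref{eq:f} follows. In particular, the support of $f$ shrinks to $\{v=0\}$, and $\int|f|^2dv\lesssim r_*^{2\nu}$ on every generator. So the Raychaudhuri equation remains solvable on $H$. Since $f=0$ at $v=0$, $\chih'$ is an exterior datum.

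On each generator, $f$ has amplitude $\lesssim qh^{-2}$ and varies on the scale $h^2$. By interpolation, its norms in $H_v^{1/2+\beta}$, $C_v^{0,\beta}$ and $W_v^{1,1}$ are $\lesssim qh^{-2-2\beta}$. An angular derivative at fixed $v$ costs a factor $\varrho^\eta\lesssim h^{-1}$. Interpolating again,
$$\|f\|_{L^2_vH^{1/2+\beta}(\mathbb S^2)}\lesssim\varrho^{(1/2+\beta)\eta}\|q/h\|_{L^2(S_1)}\lesssim\|qh^{-2-2\beta}\|_{L^2(S_1)}.$$
Hence $\|f\|_\beta\lesssim\|qh^{-2-2\beta}\|_{L^2(S_1)}$. We insert the definition of $p$ and use $h^2=r'\kappa'h'^2$ once more. Since $a'^2$ is the area element of $S_{r'}$, this gives
$$\|f\|_\beta\lesssim\BB(r_*)+\int_0^{s_*}e^{-(2-2\beta)\nu(s_*-s')}\,\BB(r')\,ds'+r_*^{(2-2\beta)\nu}.$$
By \eqref{eq:blue} and $\beta<1$, the right-hand side tends to zero.
\end{proof}

\section{The conclusion of the proof of part (2) of Theorem \ref{thm:main}}\label{sec:concl2}

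In this section, we compare developments in the coordinates $(u,v,\theta)$, where $v$ is the affine parameter on the outgoing light cones of the $S_r$, with $\pr_v=L$ on $\Cb$. We first show that for slow twist, a very thin pulse does not disturb what has already been constructed.

\begin{lemma}\label{lem:invisible}
Assume that $\eta\le\eta_0(1-\la)$, with $\eta_0$ small and universal. Let $\chih$ be an exterior datum of class $C^{N'}$, and let $\KK$ be a compact subset of its development, in a past set on which the coordinates $(u,v,\theta)$ are regular. Let $\chih'$ be defined by \eqref{eq:datum}. For $r_*$ sufficiently small, the development of $\chih'$ contains $\KK$. As $r_*\to0$, its metric converges to that of $\chih$, uniformly on $\KK$ and in $C^2$ on compact subsets of $\KK\cap\{v>0\}$.
\end{lemma}
\begin{proof}
Fix $s_1$ such that $\KK\subset\{s<s_1\}$. In this proof, constants may depend on $s_1$ and on $\chih$. On $[0,s_1]$ we have $\varrho\simeq r_*^{-1}$ and $\om\simeq r_*^\nu$. Let $k$ be as in Theorem \ref{thm:local}. Let $k'$ be a sufficiently large universal integer, and set $m:=k'+3$. We choose $\eta_0$ so small that $(k'+2)\eta<\nu$.

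{\bf The layer which contains the pulse.} By \eqref{eq:f}, the datum $\chih'$ has $\Psi_0=\OO(\om)$ on $H\cap\{V\le10\}$. We run the iteration $\TT\psi_0=0$, $\TT\psi_{i+1}=\FF[\psi_i]$ \emph{forwards} on $[0,s_1]$, with this initial value. On a fixed interval, the solution operator of $\TT$ preserves the classes $\OO(\om^i)$. By Lemma \ref{lem:slice}, $\psi_n=\OO(\om)$, and its defect is $O(V^n)$ and $\OO(\om^{n+1})$. So for $n$ large, Proposition \ref{prop:stab} applies with $\Lambda\lesssim r_*^{n\nu-1}$.

Removing the weights $h$ from \eqref{eq:error} costs at most a factor $r_*^{-k'}$. We fix $n$ such that $n\nu>k'+1$. A quantity $\OO(\om)$ is $O(r_*^{\nu-k'\eta})$ in $C^{k'}$. Hence $\Psi_0$ and $X-\mathring X$ tend to zero in $C^{k'}$, with respect to $V$ and $\theta$, on the slab $\{s\le s_1,V\le8\}$. So do $h$ and $h^{-1}E_A^V\cdot h^2$. By the equations $\TT\Psi_0=\FF[\Psi_0]$ and $X=X[\Psi_0]$, the same holds for derivatives in $s$, each at the cost of a bounded number of the other derivatives. In the coordinates $(u,v,\theta)$, where $v=rh^2V$, the metric in this layer is therefore uniformly close to its value on $\Cb$.

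{\bf A new incoming cone.} Let $\Cb'=\{V=T(s,\theta)\}$ be the incoming null hypersurface issuing from the sphere $H\cap\{V=6\}$. The eikonal equation reads
$$(\pr_s+rb)T=E_3^V-hE_3^B\pr_BT-\frac12\sum_A\big(E_A^V-hE_A^B\pr_BT\big)^2 .$$
By the method of characteristics, $T$ exists on $[0,s_1]$, and $T\to6$ in $C^{k+4}$. The sections $\{s={\rm const}\}$ of $\Cb'$ have inverse metric $r^{-2}\sum_AE_A^BE_A^C$, evaluated at $V=T$. In the coordinates $(s,\theta)$, the generator of $\Cb'$ is $\pr_s+rb+o(1)$. Since $\tr\chib\ne0$, the Raychaudhuri equation determines the affine parameter from these quantities. So the intrinsic data on $\Cb'$ converge in $C^{k}$ to those on $\Cb$.

{\bf The region behind the pulse.} On $H\cap\{V\ge6\}$ we have $\chih'=\chih$. By \eqref{eq:f}, the integrals in $v$ of $f$ and $|f|^2$, and of their angular derivatives up to order $k'$, tend to zero. The metric, the expansion and the torsion on $H$ are determined from the shear by transport equations. So they change by $o(1)$ in $C^{k+1}$ on $H\cap\{V\ge6\}$. The sphere $\{V=6\}$ is the graph of $v=6h^2$, which tends to zero in $C^{k'}$.

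Thus the characteristic data on $\Cb'\cup(H\cap\{V\ge6\})$ converge in $C^k$ to the data of $\chih$ on $\Cb\cup H$. By part (2) of Theorem \ref{thm:local}, their developments converge on a neighbourhood of $\KK$. The generators of the outgoing light cones cross $\Cb'$ with initial values converging to those on $\Cb$. So the convergence holds in $C^2$ in the coordinates $(u,v,\theta)$. Together with the estimate in the layer, this proves the lemma.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thm:main}]
Set $\chih_0:=\chih$. Given $\chih_{j-1}$, we define $\chih_j$ by \eqref{eq:datum} with a parameter $r_*=r_j<2^{-j}\varepsilon$. The function $\chih^\sharp$ depends only on the cone, so no regularity is lost from one step to the next. The development $\g_j$ of $\chih_j$ contains a trapped sphere $S^j$, located at $v>0$ on the outgoing light cone of $S_{r_j}$. Let $\KK_j$ be a compact neighbourhood of the causal past of $S^1,\dots,S^j$, on which the coordinates are regular.

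By Lemmas \ref{lem:size} and \ref{lem:invisible}, we can choose $r_j$ so small that
\begin{itemize}
\item $\chih_j-\chih_{j-1}$ is supported in $\{v<2^{-j}\varepsilon\}$, and is less than $2^{-j}\varepsilon_j$ in the norm $\|\cdot\|_\beta$ and in $L^\infty_\theta L^2_v$;
\item $\g_j$ is defined on $\KK_{j-1}$, and $\g_j-\g_{j-1}$ is less than $2^{-j}\varepsilon_j$ in $C^0(\KK_{j-1})$ and in $C^2(\KK_{j-1}\cap\{v\ge v_j\})$.
\end{itemize}
Here $v_j\downarrow0$ is less than half the minimum of $v$ on the spheres constructed so far. The numbers $\varepsilon_j\le\varepsilon$ are decreasing, and so small that these spheres stay trapped, and the Raychaudhuri equation on $H$ stays solvable, under all later changes.

The data $\chih_j$ converge to an exterior datum satisfying \eqref{eq:close}. On each set $\{v\ge c>0\}$ the sequence is eventually constant. The metrics $\g_j$ converge on the union of the $\KK_j$, locally uniformly, and in $C^2$ for $v>0$. The limit solves the vacuum equations for $v>0$, attains the data on $\Cb$ and $H$, and contains all the trapped spheres $S^j$. This finishes the proof of Theorem \ref{thm:main}.
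\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RSR}]
We use the following properties of the construction in \cite{RSR}, after rescaling the initial outgoing cone to $u=-1$. For every $N$ and every sufficiently small value of the parameter,
\begin{itemize}
\item the solution is self-similar along the past cone of the singularity: the quantities $r^{-2}\gamma$, $rb$, $\zeta$, $r^{-1}\chi$ and $r\Lb(\log\kappa)$ are independent of $u$ and of class $C^N$;
\item $\kappa\simeq r^{-\alpha}$ for some $\alpha>0$;
\item $\alpha$, $\|rb\|_{C^1}$ and $|r\,\tr\chib+2|$ tend to zero with the parameter;
\item the exterior datum $\chih$ is of class $C^N$ for $v>0$, and H\"older continuous up to $v=0$, with some exponent $\beta_0>0$.
\end{itemize}
Set $\la=\frac14$ and $\eta=\min\{\frac18,\frac{\eta_0}2\}$, and let $N$ be given by Theorem \ref{thm:main}. For a small value of the parameter, the cone is of Type I with these exponents, and \eqref{eq:blue} holds for $\beta<\frac\alpha{1-\alpha}$. Fix such a $\beta$ with $0<\beta<\beta_0$. The exterior data
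$$\chih(0)+\big(1-\xi(v/\ell)\big)\big(\chih(v)-\chih(0)\big)$$
are of class $C^{N'}$ up to $v=0$, and converge to $\chih$ in $C^{0,\beta}_v$, uniformly in $\theta$, as $\ell\to0$. It remains to apply part (2) of Theorem \ref{thm:main} to each of them.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} X. An, \emph{Naked singularity censoring with anisotropic apparent horizon}, Ann. of Math. 201 (2025).
\bibitem{AL} X. An, J. Luk, \emph{Trapped surfaces in vacuum arising dynamically from mild incoming radiation}, Adv. Theor. Math. Phys. 21 (2017).
\bibitem{Chr94} D. Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. 140 (1994).
\bibitem{Chr99} D. Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. 149 (1999).
\bibitem{Chr09} D. Christodoulou, \emph{The formation of black holes in general relativity}, European Mathematical Society, 2009.
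\bibitem{Cic} S. Cicortas, \emph{Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in $2+1$ dimensions}, arXiv:2605.19143.
\bibitem{Cz} S. Czimek, \emph{The localised bounded $L^2$-curvature theorem}, arXiv:1807.08306.
\bibitem{CG} S. Czimek, O. Graf, \emph{The spacelike-characteristic Cauchy problem of general relativity in low regularity}, arXiv:1909.07355.
\bibitem{KLR} S. Klainerman, J. Luk, I. Rodnianski, \emph{A fully anisotropic mechanism for formation of trapped surfaces in vacuum}, Invent. Math. 198 (2014).
\bibitem{KR} S. Klainerman, I. Rodnianski, \emph{On the formation of trapped surfaces}, Acta Math. 208 (2012).
\bibitem{KRS} S. Klainerman, I. Rodnianski, J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015).
\bibitem{LiLiu} J. Li, J. Liu, \emph{Instability of spherical naked singularities of a scalar field under gravitational perturbations}, J. Differential Geom. 120 (2022).
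\bibitem{LiuLi} J. Liu, J. Li, \emph{A robust proof of the instability of naked singularities of a scalar field in spherical symmetry}, Comm. Math. Phys. 363 (2018).
\bibitem{Luk} J. Luk, \emph{On the local existence for the characteristic initial value problem in general relativity}, Int. Math. Res. Not. (2012).
\bibitem{LR} J. Luk, I. Rodnianski, \emph{Nonlinear interaction of impulsive gravitational waves for the vacuum Einstein equations}, Camb. J. Math. 5 (2017).
\bibitem{NP} E. Newman, R. Penrose, \emph{An approach to gravitational radiation by a method of spin coefficients}, J. Math. Phys. 3 (1962).
\bibitem{NU} E. Newman, T. Unti, \emph{Behavior of asymptotically flat empty spaces}, J. Math. Phys. 3 (1962).
\bibitem{Pen} R. Penrose, \emph{Gravitational collapse: the role of general relativity}, Riv. Nuovo Cim. 1 (1969).
\bibitem{RT} M. Reiterer, E. Trubowitz, \emph{Strongly focused gravitational waves}, Comm. Math. Phys. 307 (2011).
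\bibitem{Ren} A. Rendall, \emph{Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations}, Proc. Roy. Soc. London A 427 (1990).
\bibitem{RSR} I. Rodnianski, Y. Shlapentokh-Rothman, \emph{Naked singularities for the Einstein vacuum equations: the exterior solution}, Ann. of Math. 198 (2023).
\bibitem{SR} Y. Shlapentokh-Rothman, \emph{Naked singularities for the Einstein vacuum equations: the interior solution}, preprint, 2022.
\bibitem{Si} J. Singh, \emph{High regularity waves on self-similar naked singularity interiors: decay and the role of blue-shift}, preprint, 2024.
\bibitem{Zh} W. Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results}, arXiv:2605.16235.
\end{thebibliography}

\end{document}
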